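\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title[Simultaneous non-vanishing of quadratic twists]{Simultaneous non-vanishing of quadratic twists of arbitrarily many newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finitely many holomorphic newforms of even weights, trivial character and root number $+1$. We prove that there are $\gg X/\log X$ quadratic characters of conductor at most $X$ for which none of the twisted central values vanishes. Two of the forms may be arbitrary. Each of the others may be any form which is non-trivial modulo $2$, or any form whose level is not divisible by the square of a prime $p\equiv1\bmod 4$. In particular the simultaneous non-vanishing problem is solved for every pair of such newforms, and for any number of them of squarefree level.
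\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

The aim of this paper is to make the product
\begin{equation}\label{eq:product}
L(\tfrac12,f_1\otimes\chi_d)\,L(\tfrac12,f_2\otimes\chi_d)\cdots L(\tfrac12,f_m\otimes\chi_d)
\end{equation}
non-zero, where $f_1,\dots,f_m$ are given holomorphic newforms with trivial character and root number $+1$, and $\chi_d$ is a quadratic character. Theorem \ref{thm:main} does this for $\gg X/\log X$ discriminants $d\le X$, with prescribed behaviour at finitely many primes. The number of forms and their weights are arbitrary, and no initial non-vanishing is assumed. The one restriction is that at most two of the forms are \emph{exceptional}. This means both that the form is trivial modulo $2$ and that its level is divisible by the square of a prime $p\equiv 1\bmod 4$.

The proof uses Waldspurger's theorem and forms of half-integral weight modulo $2$. Its main tools are two formulas, Lemmas \ref{lem:first} and \ref{lem:deep}, for the ramification that appears when a congruence between such forms is divided by $2$ or by $4$.

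\subsection{Background}

For $m=1$ the non-vanishing of \eqref{eq:product} for infinitely many $d$ is due to Waldspurger \cite{Wa2} and Friedberg--Hoffstein \cite{FH}. For $m=2$ the existence of even one such $d$ is raised as an open problem in \cite[\S2.1]{CFH} and \cite[\S1.4]{HK}, and Anandavardhanan and Prasad \cite[Conjecture 1.3]{AP} conjectured that one may also prescribe $\chi_d$ at finitely many places. The mean value of \eqref{eq:product} for $m=2$ lies just beyond the method of Li \cite{Li}, although an upper bound is known \cite{WZ}. For larger $m$ the mean value is far out of reach.

Munshi \cite{Mu} and Kriz--Nordentoft \cite{KN} showed, under various hypotheses, that one simultaneous non-vanishing twist leads to many. Jin \cite{Ji} found explicit discriminants which work for all eigenforms of level one with the right sign. For elliptic curves, Diaconu \cite{Di} deduced simultaneous non-vanishing, for almost all admissible $d$, from Goldfeld's conjecture. A proof of that conjecture, building on Smith's work \cite{Sm1,Sm2}, has been announced by OpenAI \cite{OA}; see also Burungale--Tian \cite{BT}. These last results concern forms of weight $2$ with rational coefficients. We do not use them, and no Selmer groups appear below.

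Several of our techniques come from earlier work. Multiplying by the theta function to bring in Galois representations modulo $2$ is the method of Ono and Skinner \cite{OS}. The congruence \eqref{eq:square} is used in \cite{Ji}. Configurations of primes with prescribed residue symbols are combined with coefficients of weight $3/2$ in \cite{OA,BT}. Lemma \ref{lem:first} is an analogue of the finite--singular relation for Kolyvagin systems \cite{MR}. Placing twists on a grid and moving one $2$-adic digit at a time by iterated commutators is modelled on Smith's treatment of Selmer groups \cite{Sm1}.

\section{Setup and results}

\subsection{Newforms and quadratic twists}

Let $f$ be a cuspidal holomorphic newform of even weight $2\kappa$, level $N$ and trivial character. We normalize $L(s,f)$ so that the central point is $\frac12$, and we write $\chi_d$ for the character of $\Q(\sqrt d)$. The root number of $f\otimes\chi_d$ depends only on the sign of $d$ and on its square classes in $\Q_p$ for $p\mid 2N$.

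We call $f$ \emph{trivial modulo $2$} if, for every prime $p\nmid 2N$, its $p$-th Fourier coefficient lies in every prime ideal above $2$ of the coefficient field. We call $f$ \emph{exceptional} if it is trivial modulo $2$ and $p^2\mid N$ for some prime $p\equiv1\bmod4$.

\subsection{Statement of results}

\begin{theorem}\label{thm:main}
Let $f_1,\dots,f_m$ be newforms of even weights, trivial character and root number $+1$, at most two of which are exceptional. Let $S$ be a finite set of primes. For large $X$ there are $\gg X/\log X$ fundamental discriminants $0<d\le X$ such that $\chi_d(p)=1$ for all $p\in S$ and
$$L(\tfrac12,f_i\otimes\chi_d)\ne0\qquad\text{for } i=1,\dots,m.$$
\end{theorem}

Twisting first by $\chi_{d_0}$, we obtain the conjecture of Anandavardhanan and Prasad for holomorphic forms over $\Q$ with trivial character.

\begin{corollary}
Let $f_1,f_2$ be any newforms of even weights and trivial character, and suppose that $f_1\otimes\chi_{d_0}$ and $f_2\otimes\chi_{d_0}$ have root number $+1$. Then $L(\frac12,f_1\otimes\chi)L(\frac12,f_2\otimes\chi)\neq0$ for infinitely many quadratic characters $\chi$ which agree with $\chi_{d_0}$ at any given finite set of places.
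\end{corollary}

\begin{corollary}
Any finite set of newforms of even weights, squarefree levels, trivial character and root number $+1$ has infinitely many simultaneously non-vanishing quadratic twists.
\end{corollary}

\begin{remark}
Theorem \ref{thm:main} should remain true with three or more exceptional forms, but we do not prove this. The hypothesis is used only in Proposition \ref{prop:start}.
\end{remark}

\section{Preliminaries}

\subsection{Forms of half-integral weight}

Let $G=\Gal(\overline\Q/\Q)$ and $\theta(z)=\sum_{n\in\mathbb Z}e(n^2z)$. For an odd prime $p$ and $p\nmid n$ put
$$\iota_p(n)=\tfrac12\big(1-(\tfrac np)\big)\in\{0,1\}.$$
We also view $\iota_p$ as a function on $G$. Given a place above $p$, we write $\varphi_p$ for an arithmetic Frobenius element, $I_p$ for the inertia group, and $\tau_p$ for any element of $I_p$ with $\iota_p(\tau_p)=1$.

\begin{prop}\label{prop:wald}
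Let $f$ be as in Section 2.1, and let $S$ be a finite set of primes containing those dividing $2N$. Let $S_0\subset S$ consist of primes not dividing $2N$. Let $\nu>0$ be prime to $S$, and suppose that $f\otimes\chi_\nu$ has root number $+1$. There is a non-zero cusp form $F=\sum F(n)e(nz)$ of weight $\kappa+\frac12$, whose level has the elements of $S\setminus S_0$ as its prime factors, with the following properties.
\begin{enumerate}
\item Its character $\psi$ has $2$-power order. Its coefficients lie in a number field and have bounded denominators. It is a Hecke eigenform away from the level, and its Shimura lift is a twist of $f$.
\item If $F(n)\ne0$, then $L(\frac12,f\otimes\chi_n)\neq0$, and $n/\nu\in\mathbb Z_p^{\times2}$ for all $p\in S\setminus S_0$.
\item If $p\equiv1\bmod 4$ and $p\,\|\,N$, then $F(z)\theta(pz)$ is a linear combination of forms $\xi(ez)$, where the $\xi$ are newforms whose $2$-adic Galois representations have trace $0$ at $\tau_p$.
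\end{enumerate}
\end{prop}

\begin{proof}
By \cite{FH} there is $n_1>0$, in the square class of $\nu$ at every $p\in S$, with $L(\frac12,f\otimes\chi_{n_1})\ne0$. Waldspurger \cite{Wa1,Wa2} attaches to this twist a non-zero cuspidal representation $\tilde\pi$ of the metaplectic cover of $\mathrm{SL}_2$; see also \cite{BM}. It is holomorphic of weight $\kappa+\frac12$, it is unramified outside $S\setminus S_0$, and its $n_1$-th Fourier coefficient is not identically zero. Its $n$-th coefficient vanishes identically unless $L(\frac12,f\otimes\chi_n)\ne0$ and every local component has a Whittaker model for $n$.

Take a pure tensor of lowest weight, spherical outside $S\setminus S_0$, with a non-zero coefficient at some $n$ as in (2). Averaging over translations cuts its support down to a small neighbourhood of $n$ at each $p\in S\setminus S_0$. We may then project onto any character of the diagonal torus of the correct parity, and we choose one of $2$-power order. This gives (1) and (2), apart from algebraicity.

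For $p$ as in (3), $\tilde\pi_p$ is a special or an odd Weil representation. It has a Whittaker model for exactly one square class of units. It also has a vector of level dividing $p^2$, with a character modulo $p$ of $2$-power order, whose Whittaker value at that class is non-zero; these are the vectors used for squarefree level in \cite{BM}. We use this vector at $p$, and discard the coefficients at multiples of $p$.

Then $\Phi(z)=F(z/p)\theta(z)$ is a form on $\Gamma(p)\cap\Gamma_1(M)$ with $p\nmid M$. None of its translates under $\mathrm{SL}_2(\F_p)$ contains a term $e(nz/p)$ with $(\frac{n\nu}p)=-1$, and $\Phi$ itself has no term with $p\mid n$. So $\Phi$ lies in the sum of the constituents of dimension $(p\pm1)/2$. That sum is stable under the Hecke operators, since this set of representations is stable under $\mathrm{GL}_2(\F_p)$. Thus each newform $\xi$ which occurs has depth zero at $p$, and its type is isomorphic to its quadratic twist. By local--global compatibility \cite{Ca} the same is true of its Galois representation restricted to $I_p$, which gives (3).

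All these conditions are linear with algebraic coefficients, so by \cite[Lemma 8]{SS} we may take $F$ algebraic with bounded denominators.
\end{proof}

\subsection{Reduction modulo 2}

Fix such an $F$ and an isomorphism $\mathbb C\cong\overline\Q_2$. Let $E$ be a sufficiently large finite extension of $\Q_2$, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. Let $\rho:G\to\mathrm{GL}_2(\cO)$ belong to the Shimura lift of $F$, and put $\alpha=\operatorname{tr}\rho$.

A \emph{level} $M$ is a multiple of the level of $F$. Only its prime factors matter: a form has level $M$ if it is on $\Gamma_1(M^k)$ for some $k$. Let $\cS(M)$ be the space of cusp forms $a$ of weight $\kappa+\frac12$ and level $M$, with coefficients $a(n)\in E$, such that for all $p\nmid M$ we have $\langle p\rangle^2a=\psi(p)^2a$ and
\begin{equation}\label{eq:hecke}
a(p^2n)+p^{\kappa-1}\Big(\frac{(-1)^\kappa n}p\Big)(\langle p\rangle a)(n)+p^{2\kappa-1}\psi(p)^2a(n/p^2)=\alpha(\varphi_p)a(n).
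\end{equation}
Here $\langle p\rangle$ is the diamond operator. The union $\cS$ of these spaces contains $F$. It is stable under multiplication of the coefficients by a quadratic or principal character, and under the operators
$$(U_ra)(n)=a(rn),\qquad (V_ra)(n)=a(n/r).$$
These two operators multiply the exact level by at most $r$, and the character by $\chi_r$ \cite{Sh}.

Let $\xi$ run over all newforms of weight $\kappa+1$, of all levels and characters. Their Galois representations map $G$ into $\prod_\xi M_2(\overline\Q_2)$. Write $t$ and $\delta$ for the trace and determinant on this product. Let $\T$ be the $\cO$-algebra generated by all $t(\sigma)$ and $\delta(\sigma)$ with $\sigma\in G$, and let $\A$ be the $\T$-span of the image of $G$. For $x\in\A$ put $\bar x=t(x)-x$. Then $x\bar x=\delta(x)$ and
\begin{equation}\label{eq:CH}
t(x)t(y)=t(xy)+t(x\bar y),\qquad xy+yx=t(x)y+t(y)x-t(x\bar y).
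\end{equation}
The ring $\T$ acts on cusp forms of weight $\kappa+1$, with $t(\varphi_r)=T_r$ and $\delta(\varphi_r)=r^\kappa\langle r\rangle$ for primes $r$ outside the level. By Chebotarev's theorem it preserves the forms with coefficients in $\cO$.

We say that a prime $r$ is \emph{close to} $\sigma\in G$ if it divides none of the levels in use and, for a suitable place, $\varphi_r$ and $\sigma$ agree in a finite quotient of $G$. The quotient is always taken large enough for the finitely many forms and fields introduced up to that point. Such primes have positive density.

Suppose that a form of weight $\kappa+1$ and level $M$ has coefficients in $\cO$, and that those at integers prime to $M'$ are divisible by $\varpi^k$. Using a prime $r$ close to $\sigma$, we see that its images under $t(\sigma)$ and $\delta(\sigma)$ have the same property. Hence so does its image under $T_n$ for $(n,M)=1$, and the divisibility holds at all $n$ prime to $M$.

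Unless we say otherwise, we therefore look only at coefficients whose index is prime to all the levels in use. We call $a\in\cS$ \emph{integral} if these lie in $\cO$, and we write $a\equiv b$ if they agree modulo $2\cO$. The other coefficients may be deleted without changing the level. Since $\theta\equiv1\bmod2$, we have $a\equiv a\theta$. So $\T$ acts on the classes of integral elements of $\cS$, by
$$t(\sigma)a\equiv U_ra,\qquad \delta(\sigma)a\equiv\langle r\rangle a\qquad(r\text{ close to }\sigma).$$
Comparing \eqref{eq:hecke} with the formula for $T_r^2$ gives
\begin{equation}\label{eq:square}
t(\sigma)^2a\equiv\alpha(\sigma)a,\qquad \delta(\sigma)^2a\equiv\psi(\sigma)^2a .
\end{equation}

For integral $a$ let
$$\fn_a=\{y\in\A:\ t(xy)a\equiv0\text{ for all }x\in\A\}.$$
This is a two-sided ideal of finite index, stable under $y\mapsto\bar y$. We call $a$ \emph{unramified at $p$} if $\tau-1\in\fn_a$ and $\delta(\tau)a\equiv a$ for all $\tau\in I_p$. This holds when $p$ does not divide the level. In that case we also have
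\begin{equation}\label{eq:iota}
t(x(\tau-1))(\iota_pa)\equiv\iota_p(\tau)\,t(x)a\qquad(x\in\A,\ \tau\in I_p),
\end{equation}
as one checks for $x\in G$. Let $\cV_M$ be the set of classes of integral forms which are unramified at every $p\nmid M$.

\begin{lemma}\label{lem:finite}
The set $\cV_M$ is finite. There is a finite Galois extension $K_M\supset\Q(i)$ of $\Q$, unramified outside $M$, with the following property. If $a\in\cS$ is integral, $\mathfrak j\supset\fn_a$ is a two-sided ideal, and $G\to(\A/\mathfrak j)^\times$ is unramified outside $M$, then this map factors through $\Gal(K_M/\Q)$.
\end{lemma}

\begin{proof}
Let $K_0$ be the field cut out by $\psi$, $\chi_{-1}$ and $\rho\bmod 2$. For $\sigma\in G_{K_0}$, \eqref{eq:square} gives $\sigma^4=t(\sigma)^2\sigma^2+\delta(\sigma)^2=1$ in $\A/\mathfrak j$. So the image of $G_{K_0}$ is a $2$-group of exponent dividing $4$. Its number of generators is bounded in terms of $M$, and hence so is its order, by Sanov's theorem \cite{Sa}. By Hermite's theorem only finitely many fields occur. Let $K_M$ contain them all, as well as the quadratic extensions of $K_0$ unramified outside $M$.

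On $\cV_M$ the operators $t(\sigma)$ and $\delta(\sigma)$ now depend only on the image of $\sigma$ in $\Gal(K_M/\Q)$, and their squares are scalars. So $\T$ acts through a fixed finite ring. Since the class of $a$ is determined by the linear form $T\mapsto(Ta)(1)\in\cO/2$, the set $\cV_M$ is finite.
\end{proof}

\subsection{Ramification at a new prime}

\begin{lemma}\label{lem:local}
Let $p\nmid M$, $\tau\in I_p$ and $Y=\tau-1$. On cusp forms of weight $\kappa+1$ for $\Gamma_1(M^kp)$ we have
$$\delta(Y)=1-t(\tau)+\delta(\tau)=0,\qquad U_p\,t(xY)=t(x\bar\varphi_pY)\quad(x\in\A).$$
\end{lemma}

\begin{proof}
We check this for each newform $\xi$. If $p$ does not divide its conductor, then $Y=0$. Otherwise $p$ divides the conductor once. By \cite{Ca} the coinvariants of $I_p$ are then one-dimensional, and $\varphi_p$ acts on them by the eigenvalue of $U_p$. The image of $Y$ lies in the kernel of the map to the coinvariants. On this line $\varphi_p$ acts by its other eigenvalue, so $\bar\varphi_p$ acts by that of $U_p$.
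\end{proof}

\begin{lemma}\label{lem:first}
Let $a,a_1\in\cS(M)$ be integral, let $p\nmid M$, and suppose that $b=\frac12(U_pa-a_1)$ is integral. Then
$$t(x(\tau-1))\,b\equiv\iota_p(\tau)\,t(x\bar\varphi_p)\,a\qquad(x\in\A,\ \tau\in I_p).$$
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_p$ and $Y=\tau-1$. Delete the coefficients of $a$ and $a_1$ at integers not prime to $M$. Since $T_p\equiv U_p+V_p\langle p\rangle$, all the coefficients of
$$b^*=\tfrac12(U_pa+V_p\langle p\rangle a-a_1)$$
lie in $\cO$. We have $b^*\equiv b$, and Lemma \ref{lem:local} applies to $b^*\theta$.

Take a prime $r\neq p$ close to $\varphi$ and write $a_1=U_ra+2e$, with $e$ integral of level $Mr$. For $n$ prime to $Mpr$ we have $a_1(pn)=a_1(rn)+2b(rn)+2e(pn)$. Therefore
$$2b^*(pn)+2b(rn)=a(p^2n)+(\langle p\rangle a)(n)-a_1(rn)-2e(pn).$$
Substitute \eqref{eq:hecke} for $a(p^2n)$, and use $(\frac np)=1-2\iota_p(n)$ and $U_pe\equiv t(\varphi)e$. This gives
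$$U_pb^*+t(\varphi)b\equiv\iota_p\,\delta(\varphi)a+u,$$
where $u$ is integral of level prime to $p$. Now apply $t(xY)$. By Lemma \ref{lem:local} the left side becomes $t(x(\bar\varphi+t(\varphi))Y)b\equiv t(x\varphi Y)b$. By \eqref{eq:iota} the right side becomes $\iota_p(\tau)\delta(\varphi)t(x)a$. Replacing $x$ by $x\varphi^{-1}$ finishes the proof.
\end{proof}

\subsection{An outline of the proof}

For a prime $q$, the coefficient $a(q)$ modulo $2$ is determined by $\varphi_q$. But the conditions on $\varphi_q$ which make this residue non-zero for different forms need not be compatible. We therefore construct one probability space of twists on which each of the $m$ coefficients vanishes with very small probability. This requires control of many $2$-adic digits.

In Section \ref{sec:aux} we construct products of primes, called anchors. After an anchor has been put into the twist, any prime in a certain Chebotarev class restores the original form modulo $2$. Using many anchors we get a grid of twists on which $k$-fold differences of the coefficients are divisible by $2^k$. The quotients are again coefficients of modular forms, so modulo $2$ they are governed by the Frobenius element of one last prime $q$. In Section \ref{sec:identities} we compute how they change when $\varphi_q$ is multiplied by certain iterated commutators, and we show that the change is non-zero. We then insert these commutators at random. By the Appendix, each new range of digits removes a fixed proportion of the remaining zeros.

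\section{Auxiliary primes}\label{sec:aux}

\subsection{Deep primes}

Let $M$ be a level. Choose a finite set $\mathcal P$ of primes not dividing $M$ whose Frobenius classes cover $\Gal(K_M/\Q)$, and put $M'=M\prod_{r\in\mathcal P}r$. We call a prime $\ell$ \emph{deep} for $M$ if $\ell\equiv1\bmod 8M'$, if $\rho(\varphi_\ell)\equiv1\bmod8$, and if $\ell$ splits completely in $K_{M'}$ and in the ray class field of $K_M$ modulo $8M$. Together these say that $\ell$ splits completely in a fixed field unramified outside $M'$.

\begin{lemma}\label{lem:deep}
Let $\ell$ be deep for $M$, put $Y=\tau_\ell-1$, and let $a\in\cS(M)$ be integral. Then
$$a'=\tfrac12U_\ell a-\iota_\ell a$$
is integral, its class depends only on that of $a$, and it is unramified wherever $a$ is. If $\tilde a\in\cS(M)$ is integral and $\tilde a\equiv a'$, then $H=\frac12(a'-\tilde a)$ satisfies
\begin{gather}
t(\tau_\ell)H\equiv\iota_\ell a+\tilde a,\label{eq:H1}\\
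t(xY)\,t(yY)H\equiv t(xYyY)H\equiv t(x\bar y)\,a\qquad(x,y\in\A).\label{eq:H2}
\end{gather}
\end{lemma}

\begin{proof}
Step 1 treats $a'$ and Step 2 proves \eqref{eq:H1}. Step 3 reduces \eqref{eq:H2} to the computation of a Frobenius element, which is done in Step 4.

\textbf{Step 1.} For every integral $e$ of level $M'$ we have $U_\ell e\equiv t(1)e\equiv0$. So $e\mapsto e'$ is a linear map which preserves integrality, and hence congruences. Lemma \ref{lem:first} and \eqref{eq:iota} show that $t(x(\tau-1))a'\equiv0$ for $\tau\in I_\ell$. The diamond operators of $I_\ell$ act on both terms of $a'$ by signs. Thus $a'\in\cV_M$.

Suppose that $a$ is unramified at $p\mid M$. Given $\tau\in I_p$ and $x\in G$, choose $r,r'\in\mathcal P$ in the classes of $x\tau$ and $x$. The map $e\mapsto e'$ commutes with $U_r$, with $U_{r'}$ and with the diamond operator of $\tau$. So $U_ra\equiv U_{r'}a$ implies $U_ra'\equiv U_{r'}a'$, and $\delta(\tau)a\equiv a$ implies $\delta(\tau)a'\equiv a'$. Hence $a'$ is unramified at $p$.

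\textbf{Step 2.} In this step we keep the coefficients at multiples of $\ell$, and we take $a$ and $\tilde a$ to be supported on integers prime to $M$. Write $U=U_\ell$, $V=V_\ell$ and $\chi=(\frac\cdot\ell)$. By \eqref{eq:hecke},
$$U^2a\equiv2a-\chi a-V^2a\pmod 8.$$
The forms $P=\frac12(U-V)a$ and $Q=UP$ have coefficients in $\cO$, since $T_\ell$ kills $a$ modulo $2$. The congruence shows that $UQ\equiv P\bmod4$, and that $Q(n)\equiv\iota_\ell(n)a(n)\bmod4$ for $\ell\nmid n$.

Put $C=P-Q-\tilde a+V\tilde a$. Since $U\tilde a\equiv V\tilde a\bmod 2$, we have $UC\equiv C\bmod2$. Also $C(n)\equiv0\bmod 2$ for $\ell\nmid n$. It follows that all the coefficients of $H^*=C/2$ lie in $\cO$. Moreover $H^*(n)\equiv H(n)\bmod 2$ for $\ell\nmid n$, and Lemma \ref{lem:local} applies to $H^*\theta$. The diamond operator of $\tau_\ell$ negates $P$ and $V\tilde a$, and fixes $Q$ and $\tilde a$. Hence
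$$t(\tau_\ell)H^*\equiv(1-\delta(\tau_\ell))H^*\equiv P+V\tilde a,$$
which gives \eqref{eq:H1}. Lemma \ref{lem:local} also gives $\delta(Y)H\equiv0$. By \eqref{eq:CH}, this proves the first congruence in \eqref{eq:H2}.

\textbf{Step 3.} For the second congruence we may assume $x\in G$. Choose primes $p$ and $p'$ close to $\tau_\ell x$ and $x$, and put $\epsilon=\chi(p')=-\chi(p)$. The forms
$$b=\tfrac12(U_p-U_{p'})a,\qquad b^+=b+U_{p'}a,\qquad e=\tfrac12(U_p-U_{p'})\tilde a$$
are integral of level prime to $\ell$. From $4H=U_\ell a-a+\chi a-2\tilde a$ we get
$$t(xY)H\equiv(U_p-U_{p'})H=\tfrac12(U_\ell b-b-\epsilon b^+)+\epsilon\,\iota_\ell b^+-e.$$
The first term on the right is integral, because the others are. Lemma \ref{lem:first} at $\ell$ and \eqref{eq:iota} give
\begin{equation}\label{eq:double}
t(yY)t(xY)H\equiv t(y(\bar\varphi_\ell-1))b+t(y)t(x)a.
\end{equation}
We claim that $\varphi_\ell-\tau_p\in\fn_b$. Granting this, and writing $Y_p=\tau_p-1$, Lemma \ref{lem:first} at $p$ gives
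$$t(y(\bar\varphi_\ell-1))b\equiv t(y)t(Y_p)b-t(yY_p)b\equiv t(y)t(x)a+t(y\bar x)a.$$
So \eqref{eq:double} equals $t(y\bar x)a=t(x\bar y)a$, as required.

\textbf{Step 4.} We prove the claim. Let $K=K_M$, and let $\mathfrak i$ be the two-sided ideal generated by the $\tau-1$ with $\tau\in I_p\cup I_{p'}$. Lemma \ref{lem:first} shows that $\mathfrak i\,\fn_a\subset\fn_b$ and that $\tau_p-\tau_{p'}\in\fn_b$. For $\sigma\in G_K$, Lemma \ref{lem:finite} shows that $\sigma-1$ lies in both $\fn_b+\mathfrak i$ and $\fn_a$. Hence $(\sigma-1)(\sigma'-1)\in\fn_b$ for $\sigma,\sigma'\in G_K$. So the image of $G_K$ in $(\A/\fn_b)^\times$ is the group of an abelian extension $L/K$ of exponent dividing $2$, unramified outside $Mpp'$.

Let $\mathfrak l,\mathfrak p,\mathfrak p'$ be the primes of $K$ below the chosen places. As $\ell$ is deep, $\mathfrak l=(\pi)$ with $\pi\equiv1\bmod8M$. We include the Galois closure of $K(\sqrt\pi)$ among the fields used in choosing $p$ and $p'$. Now apply the product formula to the local symbols of $\pi$ in $L/K$. The symbol at $\mathfrak l$ is $\varphi_\ell$. The symbols above $M\infty$ are trivial, since $\pi$ is a square there. The symbol at $g\mathfrak p$ is $g\tau_pg^{-1}$ if $\pi$ is a non-square modulo $g\mathfrak p$, and is trivial otherwise; the same holds for $g\mathfrak p'$. Thus in $\Gal(L/K)$
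$$\varphi_\ell=\prod g\tau_pg^{-1},$$
where the product is over those $g\in\Gal(K/\Q)/\langle x\rangle$ for which $(\frac{\pi}{g\mathfrak p})\ne(\frac\pi{g\mathfrak p'})$.

Let $o$ be the order of $x$ in $\Gal(K/\Q)$. The two residue symbols are given by the action on $\sqrt\pi$ of $g(\tau_\ell x)^og^{-1}$ and $gx^og^{-1}$. The quotient of these elements is
$$\prod_{0\le i<o}(gx^i)\tau_\ell(gx^i)^{-1}.$$
The $i$-th factor moves $\sqrt\pi$ exactly when $gx^i\mathfrak l=\mathfrak l$. Since $\ell$ splits completely, this means $gx^i=1$ in $\Gal(K/\Q)$. So the trivial coset contributes and no other does, which proves the claim.
\end{proof}

\subsection{Anchors}

If $a'\equiv0$, then $H$ equals $\frac14U_\ell a$ on the squares modulo $\ell$, so its coefficients there are multiples of single coefficients of $a$. We have no control of $a'$, but we can achieve the same effect with a chain of deep primes.

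\begin{lemma}\label{lem:anchor}
Let $a\in\cS(M_1)$ be integral. There are a product $\mathbf l$ of distinct primes $\equiv1\bmod8M_1$, a prime $\ell\mid\mathbf l$, a set $\cC$ of integers defined by prescribing the Legendre symbol at each prime dividing $\mathbf l$, and an integral $H\in\cS$, with the following properties.
\begin{enumerate}
\item On $\cC$, the form $U_{\mathbf l}a$ is a power of $2$ times $H$.
\item On the set $\cC'$ obtained from $\cC$ by reversing the symbol at $\ell$, we have $t(\tau_\ell)H\equiv a$.
\item The congruences \eqref{eq:H2} hold.
\end{enumerate}
Given finitely many forms $a$, possibly belonging to different $F$, the same $\mathbf l$, $\ell$ and $\cC$ may be used for all of them.
\end{lemma}

We call $\mathbf l$ an \emph{anchor} for $a$.

\begin{proof}
Choose a set $\mathcal R\ni0$ of representatives for $\cV_{M_1}$, and a multiple $M$ of $M_1$ which is a level for all of them. Choose primes $\ell_1,\ell_2,\dots$, deep for $M$, with $\ell_{k+1}$ close to $\tau_{\ell_k}$. These requirements are compatible, since the field defining depth is unramified at $\ell_k$. Closeness here takes account of all the forms $H_k$ constructed below. It also ensures that $\ell_{k+1}$ is a non-square modulo $\ell_k$ and a square modulo each earlier $\ell_j$.

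Fix a starting index $i$. Put $a_{i-2}=0$ and $a_{i-1}=a$, and for $k\ge i$ define $a_k\in\mathcal R$ by
\begin{equation}\label{eq:recursion}
a_k\equiv a_{k-1}'+a_{k-1}+a_{k-2},
\end{equation}
where $a_{k-1}'$ is formed with the prime $\ell_k$. This makes sense by Lemma \ref{lem:deep}. Let $\eta_i=1-\iota_{\ell_i}$, let $\eta_k=\iota_{\ell_k}$ for $k>i$, and let $\cD_k$ be the set on which $\eta_i=\dots=\eta_{k-1}=1$. We claim that there are integral forms $H_k$, satisfying \eqref{eq:H2} for the prime $\ell_k$ and the form $a_{k-1}$, such that on $\cD_k$
\begin{equation}\label{eq:chain}
U_{\ell_i\cdots\ell_k}a=2^{k-i+1}(\eta_ka_{k-1}+a_k+2H_k),\qquad t(\tau_{\ell_k})H_k\equiv\eta_ka_{k-1}+a_k.
\end{equation}

For $k=i$, take $\tilde a\in\mathcal R$ and $H$ from Lemma \ref{lem:deep}, and put $H_i=H+\iota_{\ell_i}a+\frac12(\tilde a-a-a_i)$. By \eqref{eq:iota}, the added terms contribute nothing to \eqref{eq:H1} or \eqref{eq:H2}. So the claim holds for $k=i$.

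Suppose it holds for $k$, and write $\ell=\ell_{k+1}$. Apply Lemma \ref{lem:deep} to $a_k$ and $\ell$, obtaining $\tilde a_k\in\mathcal R$ and $H$. Choose $u\equiv t(\tau_{\ell_k})H_k$ of level prime to $\ell$, and put $b=\frac12(U_\ell H_k-u)$. If $n\in\cD_{k+1}$, then $\ell n\in\cD_k$ and $\eta_k(\ell n)=0$. So on $\cD_{k+1}$
$$2^{-(k-i+2)}U_{\ell_i\cdots\ell_{k+1}}a=\tfrac12U_\ell a_k+U_\ell H_k=\eta_{k+1}a_k+\tilde a_k+u+2H+2b.$$
On the same set $u\equiv a_{k-1}+a_k$, so that $\tilde a_k+u\equiv a_{k+1}$. Put
$$H_{k+1}=H+b+\tfrac12\mathbf 1_{\cD_{k+1}}(\tilde a_k+u-a_{k+1}).$$
The last term has level prime to $\ell$. By Lemma \ref{lem:first} we have $t(\tau_\ell)b\equiv u$, and $b$ contributes nothing to \eqref{eq:H2}. This proves the claim for $k+1$.

The step $(a_{k-1},a_{k-2})\mapsto(a_k,a_{k-1})$ of \eqref{eq:recursion} is given by a permutation $\Theta_k$ of the finite set $\cV_{M_1}^2$, which does not depend on $i$. If there are several forms, we take the product of these sets. Two of the permutations $\Theta_{2n}\cdots\Theta_1$ coincide, so $\Theta_{k+1}\cdots\Theta_i$ is the identity for some $i\le k$. For this starting index we get $a_k=0$ and $a_{k+1}\equiv a$, and then $a_{k-1}\equiv a$ by \eqref{eq:recursion}. The lemma follows from \eqref{eq:chain} with $\mathbf l=\ell_i\cdots\ell_k$, $\ell=\ell_k$, $H=H_k$ and $\cC=\{n\in\cD_k:\eta_k(n)=0\}$.
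\end{proof}

\section{Identities}\label{sec:identities}

\subsection{Choosing the initial forms}

We return to Theorem \ref{thm:main}. We may assume that $m\ge2$, that $f_3,\dots,f_m$ are not exceptional, and that $S$ contains $2$ and the primes dividing the levels. Each $f_i$ has its own isomorphism $\mathbb C\cong\overline\Q_2$ and its own $\cO$, $\cS$, $\T$ and $\A$. If $f_i$ is not trivial modulo $2$, we choose the isomorphism so that $\alpha$ takes a unit value. For $g,h\in G$ put
$$w(g,h)=1+g^2+h^2+(gh)^2\in\A.$$

\begin{prop}\label{prop:start}
There are a squarefree $D>0$ prime to $S$, an element $\sigma_0\in G$, and integral forms $a_1,\dots,a_m$, each with a character of $2$-power order, such that:
\begin{enumerate}
\item $a_i(n)\ne0$ implies $L(\frac12,f_i\otimes\chi_{Dn})\ne0$;
\item if $q$ is close to $\sigma_0$, then $Dq$ is a square in $\Q_p$ for all $p\in S$;
\item for each $i$ there is a product $W_i$ of elements $w(g,h)$, possibly empty, for which $\big(t(\sigma_0W_i)a_i\big)(1)\not\equiv0\bmod\varpi$.
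\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1.} We construct the forms, always scaling them to be integral and non-zero modulo $\varpi$. Take a prime $r\equiv3\bmod8$ outside $S$, and $\nu_1>0$ prime to $r$ and $S$ such that $r\nu_1$ is a square at $S$. Apply Proposition \ref{prop:wald} to $f_1\otimes\chi_r$, $S\cup\{r\}$ and $\nu_1$, with $S_0$ empty, and call the result $F$.

Suppose that $f_1$ is trivial modulo $2$. By \eqref{eq:square}, the $t(g)$ generate a nilpotent ideal in the finite ring through which $\T$ acts on $F\bmod\varpi$. Take a longest product $t(g_1)\cdots t(g_k)$ which does not kill $F\bmod\varpi$ and in which every $g_j$ inverts the eighth roots of unity. Choose distinct primes $r_j\equiv7\bmod8$ close to the $g_j$. If $f_1$ is not trivial modulo $2$, let $k=0$. Put
$$D=rr_1\cdots r_k,\qquad a_1=U_{r_1\cdots r_k}F.$$
Choose $\nu>0$ prime to $D$ and $S$, in the square class of $\nu_1r_1\cdots r_k$ at $S\cup\{r\}$. Then $D\nu$ is a square at $S$, and $\nu\equiv\pm3\bmod8$.

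For $i\ge2$, obtain $a_i$ from Proposition \ref{prop:wald} applied to $f_i\otimes\chi_D$, $S\cup\{p:p\mid D\}$ and $\nu$. For $i=2$ take $S_0$ empty. For $i\geq 3$ let $S_0$ consist of the primes $p\equiv1\bmod4$ in $S$ which do not divide the level of $f_i$. Property (1) holds.

\textbf{Step 2.} Fix $i$ and write $a=a_i$. Let $B$ be the quotient of $\A$ by the ideal of those $y$ with $t(xy)a\equiv0\bmod\varpi$ for all $x$. Let $\Gamma$ be the image of $G$ in $B^\times$. In $B$ we have $\delta(g)=1$, $g+g^{-1}=t(g)$ and $t(g)^2=\alpha(g)\in\F$ for $g\in G$. The formula $\lambda(x)=(t(x)a)(1)\bmod\varpi$ defines a linear form on $B$. On $\Gamma$ it is invariant under conjugation and inversion.

By \eqref{eq:hecke}, $a(n)$ is a unit for some squarefree $n$ prime to the level. Since $n\equiv\pm3\bmod8$, we have $n>1$. By \eqref{eq:CH}, a non-empty product of traces is a sum of traces. Hence $\lambda(\sigma^{(i)})\neq0$ for some $\sigma^{(i)}\in G$.

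Put $\sigma_0=\sigma^{(2)}$. The support of $a_2$ gives (2), and (3) holds for $i=2$. For the other $i$, the support of $a_i$ shows that $\sigma^{(i)}$ and $\sigma_0$ agree on every quadratic character of $\Gamma$. Thus
\begin{equation}\label{eq:coset}
\lambda\text{ does not vanish identically on }\sigma_0\Gamma^2,
\end{equation}
where $\Gamma^2$ is the subgroup generated by squares.

Let $B_0\subset B$ be the unital $\F$-algebra generated by the $w(g,h)$. We must show that $\lambda(\sigma_0B_0)\ne0$. By the definition of $w$, the map $g\mapsto g^2$ is a homomorphism from $G$ to the additive group $B/B_0$. Its kernel $G_1$ contains all squares.

\textbf{Step 3.} Suppose that $\alpha(\gamma)$ is a unit for some $\gamma\in G$. Then $\gamma^4\in B_0$, and $\gamma^4$ is a root of the separable polynomial $X^2+\alpha(\gamma)^2X+1$. Taking $E$ large enough, we find idempotents $e_1$ and $e_2=\bar e_1=1-e_1$ in $\F[\gamma^4]$. They and their conjugates lie in $B_0$. For $g\in G$ write
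$$g^2=\sum_{j,k,l}e_jge_kge_l.$$
If $j\ne k$, then $e_jge_k=e_jg^{-1}e_k$, so the term equals $e_j(g^{-1}e_kg)e_l\in B_0$. The case $k\ne l$ is similar. If $j=k=l$, the term is $t(ge_j)^2e_j$. This lies in $\F e_j$, because $ge_j$ is an $\F$-linear combination of group elements. Hence $\Gamma^2\subset B_0$, and \eqref{eq:coset} gives (3).

\textbf{Step 4.} Suppose that $f_i$ is trivial modulo $2$ and $i\neq2$. Then $g^4=1$ for all $g\in\Gamma$. We claim that $G_1$ contains $G_{\Q(\sqrt2)}$.

For $i=1$, maximality in Step 1 shows that $t(g)=0$ in $B$, and so $g^2=1$, whenever $g$ inverts the eighth roots of unity. These elements generate $G_{\Q(\sqrt2)}$.

For $i\ge3$ it is enough to show that $G_1$ contains complex conjugation, which is clear, and $\tau_p$ for every odd $p$. If $p\equiv1\bmod4$, then $t(\tau_p)=0$ in $B$. This follows from Proposition \ref{prop:wald}(3) if $p$ divides the level of $f_i$, since $f_i$ is not exceptional, and otherwise $p$ does not divide the level of $a_i$. So $\tau_p^2=1$. If $p\equiv3\bmod4$, the tame relation gives $(\tau_p\varphi_p)^2=\tau_p^{1+p}\varphi_p^2=\varphi_p^2$ in $\Gamma$. In both cases $\tau_p\in G_1$, and the claim follows.

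Let $\Gamma_1$ be the image of $G_{\Q(\sqrt2)}$, so that $\Gamma_1^2\subset B_0$. Since $\nu\equiv\pm3\bmod8$, we have $\Gamma=\Gamma_1\cup\sigma_0\Gamma_1$. Modulo $\Gamma_1^2$, the map $g\mapsto\sigma_0^{-1}g\sigma_0g$ is an endomorphism of $\Gamma_1$, and its image together with $\sigma_0^2$ generates $\Gamma^2$. So modulo $\Gamma_1^2$ every element of $\sigma_0\Gamma^2$ has the form $g\sigma_0^{\pm1}g^{-1}$. By \eqref{eq:coset} and the invariance of $\lambda$, it follows that $\lambda$ does not vanish on $\sigma_0\Gamma_1^2$. This gives (3).
\end{proof}

\subsection{Commutators on a grid}\label{subsec:grid}

Let $J\ge0$. The following construction is made for all the $a_i$ at once, and we drop the index $i$. We take all levels divisible by $D$ and by the primes in $S$.

Put $b_0=a$. For $j=1,\dots,J$, apply Lemma \ref{lem:anchor} to $b_{j-1}$, obtaining $\mathbf l_j$, $\ell_j$, $\cC_j$ and $H_j$. Put $b_j=\mathbf 1_{\cC_j}H_j$ and $\upsilon_j=\tau_{\ell_j}$. Then
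\begin{equation}\label{eq:implies}
b_J(n)\neq0\quad\Longrightarrow\quad a(\mathbf l_1\cdots\mathbf l_Jn)\ne0.
\end{equation}
Multiplying $\sigma_0$ by inertia elements at the primes dividing the anchors, we get $\sigma_1\in G$ such that $\sigma_1\upsilon_1\cdots\upsilon_J$ has the residue symbols prescribed by every $\cC_j$.

Next, for $j=1,\dots,J$ in turn, choose a finite set $X_j$ of primes and one further prime $x_j^0$, all close to $\upsilon_j$. We call $X_j$ the $j$-th \emph{layer}. For $x\in\prod_j X_j$ and $I\subset\{1,\dots,J\}$ put
$$c_{I,x}=\prod_{j\in I}\tfrac12(U_{x_j}-U_{x_j^0})\prod_{j\notin I}U_{x_j}\,b_J.$$
Closeness in the $j$-th layer takes account of all the forms obtained in this way from the earlier layers. So every $c_{I,x}$ is integral.

A \emph{block} is a run of $k\geq 2$ consecutive layers, and a \emph{cell} $y=(y_1,\dots,y_k)$ of the block is a choice of one prime from each of them. Consider two consecutive blocks of which $j$ is the last layer, and let $g,h\in G$. Write $(u,v)=uvu^{-1}v^{-1}$. To a cell $y$ of the first or of the second block we attach, respectively,
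\begin{align*}
\gamma_y&=(g,(\tau_{y_1},(\tau_{y_2},\dots(\tau_{y_k},\upsilon_j)\dots))),\\
\gamma_y&=(h^{-1},(\tau_{y_1},(\tau_{y_2},\dots(\tau_{y_{k-1}},\tau_{y_k})\dots))).
\end{align*}
We say that this pair of blocks \emph{carries} $w(g,h)$. Note that $\gamma_y$ is trivial in every quotient of $G$ which is unramified at one of the primes of $y$.

\begin{prop}\label{prop:commutator}
Let $I$ be a union of $s$ consecutive blocks, with $s\ge0$ even, whose successive pairs carry $w_1,\dots,w_{s/2}$. Let $x\in\prod_j X_j$, and let $\gamma_1,\dots,\gamma_s$ be attached to the cells of $x$ in these blocks. Suppose that $\sigma$ agrees with $\sigma_1$ on every field unramified at all the primes in the layers. Then
$$\Big(t\big(\sigma(\gamma_1-1)\cdots(\gamma_s-1)\big)c_{I,x}\Big)(1)\equiv\big(t(\sigma_0w_1\cdots w_{s/2})a\big)(1)\pmod\varpi.$$
\end{prop}

\begin{proof}
We remove first the layers and then the anchors, from last to first. We work modulo $2$ and write $[u,v]=uv-vu$ and $\partial_gu=gug^{-1}-u$.

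Put $Y_j=\tau_{x_j}-1$. Expand each $\gamma_l-1$ by means of
$$(u,v)-1=[u-1,v-1]u^{-1}v^{-1},\qquad u^{-1}=1-(u-1)u^{-1}.$$
Every resulting word contains each $Y_j$ of the block. The words with no repeated $Y_j$ add up to an iterated ring commutator.

Removing a layer $j\notin I$ multiplies by $t(\upsilon_j)$. By Lemma \ref{lem:first}, removing a layer $j\in I$ replaces one letter $Y_j$ by $\bar\upsilon_j$. The remaining form is unramified at $x_j$, so a word with a second $Y_j$ contributes nothing. The left side of the proposition is therefore $(Tb_J)(1)$, where
$$T=t(\sigma_1z_1\cdots z_s)\prod_{j\notin I}t(\upsilon_j).$$
Here a pair of blocks with last layer $j$, carrying $w(g,h)$, contributes two factors of the shape
$$z=\partial_g[u_1,\dots[u_{k-1},[u_k,Y]\upsilon_j^{-1}]\dots],\qquad z'=\partial_{h^{-1}}[u_1',\dots[u_{k-1}',Y]\dots].$$
In these formulas $Y=\upsilon_j-1$, and the $u_l$ and $u_l'$ are the elements $\bar\upsilon$ of the other layers of the pair.

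Since $\bar\upsilon=t(\upsilon)-\upsilon$, the element $T$ is a sum of monomials $t(\sigma')t(\sigma'')\cdots$ in which $\sigma'\sigma''\cdots$ has the residue symbols of $\cC_1,\dots,\cC_J$. The substitutions below keep this property for the anchors not yet removed. So on reaching the $j$-th anchor we may replace $b_j$ by $H_j$. If the expression then has the factor $t(\upsilon_j)$, Lemma \ref{lem:anchor}(2) allows us to delete that factor and pass to $b_{j-1}$.

The other case is that $j$ is the last layer of a pair. By \eqref{eq:CH} we have, modulo scalars,
$$[u,Y]=t(u)Y+t(Y)u,\qquad [u,v]=t(u)v\quad\text{if }t(v)=0.$$
Scalars are killed by the next commutator or by $\partial$. Both $[u,Y]$ and $[u,Y]\upsilon_j^{-1}$ have trace $0$. Also $\upsilon_j^{-1}=1-Y\upsilon_j^{-1}$. It follows that
$$zz'=\prod_lt(u_l)\prod_lt(u_l')\cdot(\partial_gY)(\partial_{h^{-1}}Y)$$
modulo the two-sided ideal generated by the elements
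$$t(Y)\,\partial_{g'}Y,\qquad t(Y)^2,\qquad t(Y)\,YvY,\qquad YvYv'Y\qquad(g'\in G,\ v,v'\in\A).$$
All four lie in $\fn_{H_j}$. This follows from \eqref{eq:H2}, because $t$ is invariant under conjugation, $t(1)=2$, and $b_{j-1}$ is unramified at $\ell_j$.

By \eqref{eq:H2} again, passing from $H_j$ to $b_{j-1}$ replaces $YvY$ by $\bar v$. So it replaces $(\partial_gY)(\partial_{h^{-1}}Y)$ by
$$\sum_{u\in\{1,g\}}\ \sum_{v\in\{1,h^{-1}\}}u\,\overline{u^{-1}v}\,v^{-1}=\sum_{u,v}t(u^{-1}v)\,uv^{-1}.$$
The factors $t(u_l)$ and $t(u_l')$ are those needed to remove the other anchors of the pair.

We end at $b_0=a$, on which $\sigma_1$ acts as $\sigma_0$. Modulo $\varpi$ we have $\delta=1$ on $a$, so the last sum becomes $\sum_{u,v}(uv^{-1})^2=w(g,h)$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:main}}

Let $W_i$ be as in Proposition \ref{prop:start}, and let $s_i$ be twice its number of factors. Choose $R\geq 1$ and $\epsilon>0$ such that
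\begin{equation}\label{eq:choice}
(1-2^{-s_i})^R+2^{s_i}\epsilon<1/m\qquad(i=1,\dots,m).
\end{equation}
For each $i$ with $s_i>0$ we set aside $R$ \emph{rounds}. The $l$-th round consists of $s_i$ consecutive blocks of $k_l$ layers each, where $k_1=2$ and $k_{l+1}=s_ik_l+1$. Its pairs carry the factors of $W_i$ in order. The sizes of its layers are those given by Lemma \ref{lem:grid} for $s_i$, $k_l$, $\epsilon$ and the group $\cO/2^{k_{l+1}}$. Different rounds use disjoint sets of layers. We make the construction of Section \ref{subsec:grid} with all these layers.

Give every cell $y$ of every block an independent uniform bit $\beta(y)\in\{0,1\}$, and put
$$\sigma(\beta)=\sigma_1\prod_y\gamma_y^{\beta(y)},$$
where the product is taken block by block in order. For each $\beta$ let $q(\beta)$ be \emph{any} prime close to $\sigma(\beta)$. Fix $i$, write $s=s_i$, and put
$$c(x)=b_J\big(x_1\cdots x_J\,q(\beta)\big)\in\cO.$$
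We show that, for uniformly random $\beta$ and $x$, the probability that $c(x)=0$ is less than $1/m$. If $s=0$, then $c(x)$ is always a unit, by Proposition \ref{prop:commutator} with $I$ empty. So let $s>0$.

For every $I$, the definition of $c_{I,x}$ gives
\begin{equation}\label{eq:expand}
c(x)=2^{|I|}c_{I,x}(q(\beta))+\sum_{j\in I}(\text{a function of $x$ independent of $x_j$}).
\end{equation}
Consider the $l$-th round of $f_i$. Fix the coordinates of $x$ and the bits which lie outside it. Taking $I$ to be one block in \eqref{eq:expand}, we see that $c\bmod2^{k_l}$ is flat in each block of the round, in the sense of the Appendix. Its zero set is that of the function $2^{k_{l+1}-k_l}c$ with values in $\cO/2^{k_{l+1}}$.

Now take $I$ to be the whole round, so that $|I|=k_{l+1}-1$. Modulo $2^{k_{l+1}}$, the first term of \eqref{eq:expand} is $2^{|I|}\big(t(\sigma(\beta))c_{I,x}\big)(1)$. It depends only on the bits of the $s$ cells of $x$, because every other cell contains a prime outside the level of $c_{I,x}$. Its alternating sum over these $s$ bits is non-zero modulo $2^{k_{l+1}}$, by Propositions \ref{prop:commutator} and \ref{prop:start}(3).

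Lemma \ref{lem:grid} therefore applies. If $P_l$ is the probability that $c(x)\equiv0\bmod2^{k_l}$, it gives
$$P_{l+1}\le(1-2^{-s})P_l+\epsilon.$$
By \eqref{eq:choice} we get $P_{R+1}<1/m$, as claimed.

Call a prime $q$ \emph{good} if there is an $x$ for which $b_J(x_1\cdots x_Jq)\ne0$ for all $m$ forms. We have shown that, however the primes $q(\beta)$ are chosen, one of them is good. Hence there is a $\beta$ such that every prime close to $\sigma(\beta)$ is good. For such a prime $q$, and the corresponding $x$, put
$$d=D\,\mathbf l_1\cdots\mathbf l_J\,x_1\cdots x_J\,q.$$
By \eqref{eq:implies} and Proposition \ref{prop:start}(1), we have $L(\frac12,f_i\otimes\chi_d)\ne0$ for every $i$.

The primes in the anchors and layers are squares at $S$. So is $Dq$, because $\sigma(\beta)$ and $\sigma_0$ agree on abelian fields unramified outside $S$. Thus $d$ is a positive fundamental discriminant with $\chi_d(p)=1$ for $p\in S$. Finally $d/q$ is bounded, so Chebotarev's theorem gives $\gg X/\log X$ such $d\le X$. \qed

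\appendix

\section{Random functions on grids}

Let $\Lambda$ be a finite abelian group. Put $\Omega_j=\{1,\dots,n_j\}^k$ and $\Omega=\Omega_1\times\dots\times\Omega_s$, and let $\mu$ denote uniform probability measure. A function $\Omega\to\Lambda$ is \emph{flat} in $\Omega_j$ if it is a sum of $k$ functions, the $l$-th of which is independent of the $l$-th coordinate of $\Omega_j$.

\begin{lemma}\label{lem:grid}
Given $\Lambda$, $k\ge1$, $s\ge0$ and $\epsilon>0$, there are $n_1,\dots,n_s$ with the following property. For each $\omega\in\Omega$ let $\Phi_\omega:\{0,1\}^s\to\Lambda$ have non-zero alternating sum. Let $\beta_j:\Omega_j\to\{0,1\}$ be independent uniformly random functions. Then
$$\mathbb E\,\max\Big[2^{-s}\mu(Z)-\mu\Big\{\omega\in Z:\ \Phi_\omega\big(\beta_1(\omega_1),\dots,\beta_s(\omega_s)\big)+\sum_{j=1}^su_j(\omega)\ne0\Big\}\Big]\le\epsilon.$$
The maximum is over all $u_j$ flat in $\Omega_j$, and over all zero sets $Z$ of functions $v:\Omega\to\Lambda$ which are flat in every $\Omega_j$.
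\end{lemma}

\begin{proof}
We use induction on $s$. For $s=0$ the bracket vanishes. For $s\geq 1$, take $n_1,\dots,n_{s-1}$ from the case $s-1$, put $\Omega'=\Omega_1\times\dots\times\Omega_{s-1}$, and fix $\beta_1,\dots,\beta_{s-1}$.

For $y\in\Omega_s$ let $Z_y\subset\Omega'$ be the slice of $Z$. For $e\in\{0,1\}$ let $m_e(y)$ be the least possible measure of
$$\Big\{\omega'\in Z_y:\ \Phi_{(\omega',y)}\big(\beta_1(\omega'_1),\dots,\beta_{s-1}(\omega'_{s-1}),e\big)+u_s(\omega',y)+\sum_{j<s}u_j'(\omega')\ne0\Big\}$$
as each $u_j'$ ranges over the functions on $\Omega'$ which are flat in $\Omega_j$. The second measure in the lemma is at least the average over $y$ of $m_{\beta_s(y)}(y)$.

The functions $m_0$ and $m_1$ are determined by $(v,u_s)$, and there are at most $|\Lambda|^{2k|\Omega'|n_s^{k-1}}$ such pairs. For each pair, the average of $m_{\beta_s(y)}(y)$ falls below that of $\frac12(m_0+m_1)$ by more than $\epsilon/4$ with probability at most $\exp(-\epsilon^2n_s^k/8)$, by Hoeffding's inequality. So for large $n_s$ the greatest shortfall has expectation at most $\epsilon/2$.

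Subtracting the expressions for $e=0$ and $e=1$ removes $u_s$. Hence $m_0(y)+m_1(y)$ is at least the minimum of the corresponding measure for $s-1$ blocks, the set $Z_y$, and the functions $\Phi_{(\omega',y)}(\cdot,1)-\Phi_{(\omega',y)}(\cdot,0)$. These functions again have non-zero alternating sums, and $Z_y$ is again admissible. Applying the case $s-1$ for each $y$ bounds the expectation in the lemma by $\epsilon/2+\epsilon/2$.
\end{proof}

\end{document}
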